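\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand\ns[1]{ \left\{ {#1} \right\} }
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dff}[1]{\textbf{\emph{#1}}}
\newcommand{\erk}{\hfill \ensuremath{\Diamond}}
\newcommand{\mc}[1]{\mathcal{#1}}

\begin{document}

\title[Finitary isomorphisms of Markov flows]{Finitary isomorphisms of Markov flows on general state spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nontrivial stationary Markov process with c\`adl\`ag paths in a Polish space is finitarily isomorphic to a Poisson point process if and only if it is exponentially ergodic. The isomorphism and its inverse can then be chosen to have coding windows with exponential tails. Earlier results needed regeneration times that are visible in the path, and did not cover, for example, Brownian motion in a bounded region of the plane. We also show that the Markov property cannot be dropped: a nonempty point process that is a finitary factor of a Poisson process need not have any Poisson process as a finitary factor.
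\end{abstract}

\maketitle

\section{Introduction}

A \dff{configuration} is a finite tuple, each entry of which is either a c\`adl\`ag function from $\R$ to a Polish space, or a locally finite subset of $\R$ whose points may carry marks in a standard Borel space. We write $T_t$ for the translation of configurations that brings time $t$ to the origin, and $y|_I$ for the restriction of a configuration $y$ to $I \subseteq \R$. By a \dff{process} we always mean a random configuration whose law is invariant under $(T_t)_{t \in \R}$; thus every process gives a measure-preserving flow. A \dff{factor} from a process $Y$ to a process $Y'$ is a measurable map $\phi$, defined on an invariant set of full measure, which commutes with translations and is such that $\phi(Y)$ has the law of $Y'$. It is an \dff{isomorphism} if it has an inverse that is a factor from $Y'$ to $Y$. We write $Y \times Y'$ for a pair of independent processes.

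A \dff{coding window} for $\phi$ is a random variable $w \in \N \cup \ns{\infty}$ with the following property: for each $n$, the event $\ns{w \leq n}$ and, on this event, $\phi(Y)|_{[-1,1]}$ are almost surely given by measurable functions of $Y|_{[-n,n]}$. The factor is \dff{finitary} if it has a coding window that is finite almost surely, and it has \dff{exponential tails} if it has one for which $\P(w > n)$ decays exponentially. Two processes are \dff{finitarily isomorphic} if there is an isomorphism between them that is finitary in both directions. We write $Y \approx Y'$ if there is one that has exponential tails in both directions. Our subject is the class of processes that are finitarily isomorphic to a homogeneous Poisson point process on $\R$.

A \dff{Markov process} is a stationary process $X = (X_t)_{t \in \R}$, with c\`adl\`ag paths in a Polish space $S$, such that $(X_t)_{t \leq 0}$ and $(X_t)_{t \geq 0}$ are conditionally independent given $X_0$. We assume neither the Feller property nor the strong Markov property. We denote the law of $X_0$ by $\pi$, and call $X$ \dff{nontrivial} if $\pi$ is not a point mass.

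Soo \cite{Soo} proved that an irreducible Markov process with finitely many states is finitarily isomorphic to a Poisson point process, provided that all states have the same holding rate and the skeleton is mixing. Spinka removed these two conditions, as a consequence of the following theorem. In it, a process is \dff{regenerative} if it is cut by a renewal point process into independent and identically distributed (i.i.d.) pieces.

\begin{theorem}[Spinka \cite{Sp}]
\label{old}
Consider a regenerative process whose regeneration times are a finitary factor of the process. If the time between regenerations has exponential tails and a non-singular convolution power, then the process is finitarily isomorphic to any Poisson point process.
\end{theorem}

Theorem \ref{old} applies to exponentially recurrent chains with countably many states and to Brownian motion on an interval, since these regenerate when they return to a fixed state. In these cases the isomorphisms have exponential tails \cite[Remark 2]{Sp}. A Markov process on a general state space usually has no state to which it returns. We will determine exactly which Markov processes are finitarily isomorphic to a Poisson point process.

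Let $\|\mu - \mu'\| = \sup_A |\mu(A) - \mu'(A)|$ denote the total variation distance, and set
$$\beta(t) = \big\| \P\big( (X_0, X_t) \in \cdot \big) - \pi \otimes \pi \big\|.$$
We say that the Markov process $X$ is \dff{exponentially ergodic} if $\beta(t)$ decays exponentially as $t \to \infty$. No uniformity in the starting point is required.

\begin{theorem}
\label{new}
Let $X$ be a nontrivial Markov process, and let $\Pi$ be a Poisson point process of any intensity. The following are equivalent.
\begin{enumerate}[(i)]
\item \label{erg} $X$ is exponentially ergodic.
\item \label{fac} $X$ is a finitary factor of $\Pi$.
\item \label{iso} $X$ is finitarily isomorphic to $\Pi$.
\item \label{tails} There is an isomorphism from $\Pi$ to $X$ such that both it and its inverse have exponential tails.
\end{enumerate}
\end{theorem}

Kosloff and Soo \cite[Question 2]{KoSo} asked whether Brownian motions reflected in bounded regions are finitarily isomorphic to Poisson point processes. Spinka settled the case of an interval, which was the setting of their paper. Theorem \ref{new} gives the answer in every dimension. In dimension two or more the processes below do not hit points, so the regeneration times used in \cite{KoSo, Sp} are not available.

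\begin{corollary}
\label{brown}
Let $d \geq 1$. The stationary versions of the following are finitarily isomorphic to any Poisson point process: reflected Brownian motion in a bounded connected smooth domain of $\R^d$, Brownian motion on a compact connected Riemannian manifold of dimension $d$, and the Ornstein--Uhlenbeck process on $\R^d$.
\end{corollary}

The equivalence of \eqref{fac} and \eqref{iso} makes sense for any process. If it always held, it would be a finitary version of Ornstein's factor theorem for the Poisson flow. Our second theorem shows that it does not, even with exponential mixing.

\begin{theorem}
\label{counter}
Let $\Pi$ be a Poisson point process. There is a nonempty point process $\Gamma$, which is a factor of $\Pi$ with exponential tails, with the following properties.
\begin{enumerate}[(a)]
\item \label{c-mix} The joint law of $\Gamma|_{(-\infty,0]}$ and $\Gamma|_{[t,\infty)}$ is within $e^{-t}$ of the product of their laws in total variation.
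\item \label{c-sinai} No Poisson point process is a finitary factor of $\Gamma$.
\item \label{c-weak} Each of $\Gamma \times \Pi$ and $\Pi$ is a finitary factor of the other, but they are not finitarily isomorphic.
\end{enumerate}
\end{theorem}

The proofs use two standard facts about Markov chains from Meyn and Tweedie \cite{MT}, stated in Proposition \ref{standard}. They borrow ideas from the earlier isomorphism theorems, as we describe next, but do not rely on those theorems.

\section{Finitarily Bernoulli systems}
\label{bern}

\subsection{Ornstein theory and Markov processes}

Bernoulli flows of infinite entropy are all isomorphic \cite{Orn}, and the Poisson point processes are among them. Feldman and Smorodinsky \cite{FS} showed that so are the irreducible chains with finitely many states. Ornstein and Shields \cite{OS} extended this to mixing Markov shifts of kernel type, which allows continuous state spaces and includes reflected Brownian motion. These results say nothing about coding windows. Theorem \ref{new} is the finitary counterpart of the theorem of Ornstein and Shields.

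\subsection{Finitary isomorphisms in discrete time}

Keane and Smorodinsky \cite{KS1, KS2} classified Bernoulli shifts and mixing Markov chains with finitely many states up to finitary isomorphism. Their method is to find a process of {\em markers} that has the same law in two systems, and then to match the {\em fillers} between the markers; see also Akcoglu, del Junco, and Rahe \cite{AJR}. Rudolph \cite{Rud} treated chains with countably many states, finite entropy, and exponential return times. Angel and Spinka \cite{AS} gave a short proof that such chains are finitary factors of i.i.d.\ sequences, and Spinka \cite{Sp2} gave a direct proof of Rudolph's theorem that allows infinite entropy. We use two ideas from these papers. One is to accept a candidate marker with a probability tuned to make the law of the markers simple \cite{Sp2}. The other is to restart a renewal process at times when it renews whatever its age \cite{AS, Sp}.

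Gabor \cite{Gab} constructed a finitary factor of an i.i.d.\ sequence that is not finitarily isomorphic to one, by hiding repeated words in the blocks of an unobserved renewal process. Our proof of Theorem \ref{counter} adapts this idea to continuous time. His example does have i.i.d.\ finitary factors of small entropy, and he asks whether there is an example with none. Theorem \ref{counter} \eqref{c-sinai} answers the analogous question for flows.

\subsection{Finitary isomorphisms of flows}

Soo and Wilkens \cite{SW} proved that Poisson point processes of different intensities are finitarily isomorphic. Building on Ball \cite{Ball} and on Holroyd, Lyons, and Soo \cite{HLS}, they select regions in which the process can be resampled, and draw extra randomness from these regions in an invertible way. Versions of this device appear in \cite{Soo, KoSo, Sp} for Poisson and renewal point processes. We will need one for an arbitrary exponentially ergodic Markov process.

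\section{The Proof of Theorem \ref{new}}

\subsection{An outline of the proof}

Throughout, $W$ denotes a Poisson point process of intensity one whose points carry i.i.d.\ marks that are uniformly distributed on $[0,1]$. We will not compare $X$ with $W$ directly; we show that each is isomorphic to $X \times W$.

In $X \times W$ we have independent times at which to observe $X$, and independent randomness with which to create regenerations by the splitting technique of Nummelin \cite{Num} and Athreya and Ney \cite{AN}. We arrange that the regenerations form an i.i.d.\ sequence, and obtain the following.

\begin{proposition}[Adding noise]
\label{adding}
If $X$ is an exponentially ergodic Markov process, then $X \times W \approx W$.
\end{proposition}

Next we show that the noise can be drawn from $X$ itself.

\begin{proposition}[Extracting noise]
\label{extract}
If $X$ is a nontrivial exponentially ergodic Markov process, then $X \approx X \times W$.
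\end{proposition}

The converse is a coupling argument.

\begin{proposition}[Necessity]
\label{necessity}
A Markov process that is a finitary factor of a Poisson point process is exponentially ergodic.
\end{proposition}

We check in Lemma \ref{windows} below that $\approx$ is transitive. The theorem then follows quickly.

\begin{proof}[Proof of Theorem \ref{new}]
Clearly \eqref{tails} implies \eqref{iso}, which implies \eqref{fac}. By Proposition \ref{necessity}, \eqref{fac} implies \eqref{erg}. If \eqref{erg} holds, then Propositions \ref{adding} and \ref{extract} give $X \approx W$, so it remains to see that $\Pi \approx W$.

Let $\Pi$ have intensity $\lambda$, and let $A_t$ be the distance from $t$ to the last point of $\Pi$ in $(-\infty, t]$. Then $A$ is a nontrivial Markov process and $A \approx \Pi$. Resampling $\Pi$ on $(-\infty,0]$ produces a copy of $A_t$ that is independent of $A_0$, and that equals $A_t$ unless $\Pi$ has no point in $(0,t]$. Hence $A$ satisfies $\beta(t) \leq e^{-\lambda t}$. Applying the two propositions to $A$, we obtain
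\begin{equation}
\label{poisson}
\Pi \approx \Pi \times W \approx W. \qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Corollary \ref{brown}]
For the two Brownian motions, the transition density at time one is continuous and positive on a compact set. It is thus bounded below, and Doeblin's theorem gives exponential ergodicity. For the Ornstein--Uhlenbeck process with correlations $e^{-at}$, the relative entropy of the law of $(X_0,X_t)$ with respect to $\pi \otimes \pi$ is $-\frac{d}{2} \log(1 - e^{-2at})$, and we apply Pinsker's inequality.
\end{proof}

\subsection{Some general tools}

We use without further comment that on standard Borel spaces, conditional laws, Radon--Nikodym derivatives, and enumerations of the atoms of a measure can be chosen to depend measurably on a parameter \cite[Chapter 1]{Kal}.

\subsubsection{Coding windows}

Call a stationary point process \dff{frequent} if the probability that it has no point in $[0,n]$ decays exponentially in $n$.

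\begin{lemma}
\label{windows}
\leavevmode
\begin{enumerate}[(a)]
\item A composition of two factors with exponential tails has exponential tails.
\item \label{recur} Let $Y$ be a finitary factor of $W$. Let $\mc E$ be a set of configurations that depends only on a bounded interval, with $\P(Y \in \mc E) > 0$. Then $\P(T_k Y \notin \mc E \text{ for } k = 1, \ldots, n)$ decays exponentially in $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let the first factor be $\phi$, with input $Y$. Let $w_k$ be its window evaluated at $T_kY$, and let $w'$ be the window of the second factor evaluated at $\phi(Y)$. Consider the event that $w' \leq n$ and $w_k \leq n$ for all integers $|k| \leq n$. This event is determined by $Y|_{[-2n,2n]}$, and on it so is the final output on $[-1,1]$. It fails with probability at most $\P(w' > n) + (2n+1) \P(w_0 > n)$.

(b) Since the factor is finitary, for large $m$ the event $\ns{Y \in \mc E}$ contains, up to a null set, an event of positive probability that depends only on $W|_{[-m,m]}$. The translates of the latter by multiples of $2m+1$ are independent.
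\end{proof}

\subsubsection{Borel isomorphisms}

\begin{lemma}
\label{borel}
Let $\kappa$ and $\kappa'$ be probability kernels from a standard Borel space $E$ to standard Borel spaces, such that $\kappa(e)$ and $\kappa'(e)$ have no atoms for any $e \in E$. There are jointly measurable maps $b$ and $b'$ such that, for each $e$, the map $b(e, \cdot)$ pushes $\kappa(e)$ forward to $\kappa'(e)$ and has the inverse $b'(e,\cdot)$ outside of null sets.
\end{lemma}

\begin{proof}
Identify the target spaces with Borel subsets of $[0,1]$. The distribution function of $\kappa(e)$ is continuous, so it pushes $\kappa(e)$ forward to Lebesgue measure, and the quantile function inverts it outside of null sets. Both functions are jointly measurable. Do the same for $\kappa'$ and compose.
\end{proof}

We will apply Lemma \ref{borel} in the following situation. A process consists of a part $Y$, which includes a frequent point process $\Lambda$, together with further marks $(M_c)_{c \in \Lambda}$. Given $Y$, these marks are independent and $M_c$ has law $\kappa(e_c)$. Here $e_c$ is a fixed function of $T_cY$ that involves $Y$ only on the closed interval between the two neighbours of $c$ in $\Lambda$. Replacing each $M_c$ by $b(e_c, M_c)$ is then an isomorphism onto the process described in the same way by $Y$ and $\kappa'$. Since $\Lambda$ is frequent, it has exponential tails in both directions. We call this \dff{recoding} the marks.

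Similarly, we may cut a configuration at the points of a frequent point process, and store each piece, translated to start at the origin, as a mark on one of its endpoints. This operation and its inverse also have exponential tails.

\subsubsection{Markov processes}

Let $X$ be a Markov process. By the Markov property, $\beta$ is nonincreasing, and for $t>0$,
\begin{equation}
\label{mix}
\big\| \mc L(X|_{(-\infty,0]}, X|_{[t,\infty)}) - \mc L(X|_{(-\infty,0]}) \otimes \mc L(X|_{[t,\infty)}) \big\| \leq \beta(t),
\end{equation}
where $\mc L$ denotes the law. In particular, if $\beta(t) \to 0$, then the flow of $X$ is mixing.

Fix a version $P_t(x,dy)$ of the law of $X_t$ given $X_0 = x$ that is jointly measurable in $t$ and $x$. We have $\pi P_t = \pi$, and for fixed $s, t \geq 0$ the identity $P_sP_t = P_{s+t}$ holds at $\pi$-almost every starting point. Let $Q = P_1$, so that $\beta(n) = \int \|Q^n(x,\cdot) - \pi\| \, \pi(dx)$ for integers $n \geq 1$.

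\begin{proposition}[See Meyn and Tweedie \cite{MT}]
\label{standard}
\leavevmode
\begin{enumerate}[(a)]
\item \label{small} If $\beta(n) \to 0$, then there are an integer $N \geq 1$, a number $\delta_0 > 0$, a Borel set $C_0$ with $\pi(C_0) > 0$, and a probability measure $\nu$ such that $Q^N(x,\cdot) \geq \delta_0 \nu$ for all $x \in C_0$.
\item \label{geom} If $\beta(n)$ decays exponentially, then there are a measurable function $V_0 \geq 1$ with $\pi V_0 < \infty$ and constants $R < \infty$ and $\theta \in (0,1)$ such that for $\pi$-almost every $x$,
$$|Q^n h(x) - \pi h| \leq R \theta^n V_0(x) \quad \text{for all $n \geq 1$ and all measurable $|h| \leq V_0$.}$$
\end{enumerate}
\end{proposition}

\begin{proof}
We explain the reduction to \cite{MT}. The distance $\|Q^n(x,\cdot) - \pi\|$ is nonincreasing in $n$, so it tends to zero on a set $S_0$ of full measure. Let $S_{k+1} = \ns{x \in S_k : Q(x,S_k) = 1}$. Then $\bigcap_k S_k$ is absorbing and has full measure, and on it the chain is $\pi$-irreducible, aperiodic, and positive recurrent. By \cite[Theorem 5.2.2]{MT}, every set of positive measure contains a set $C_0$ as in \eqref{small}.

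In case \eqref{geom}, for some $\theta_0 < 1$ the function $\sup_n \theta_0^{-n} \|Q^n(x,\cdot) - \pi\|$ is integrable, so we can find such a set on which it is bounded. This is hypothesis (i) of \cite[Theorem 15.0.1]{MT}, whose conclusion gives $V_0$, $R$, and $\theta$. Finally, $\pi V_0 < \infty$ by \cite[Theorem 14.3.7]{MT}.
\end{proof}

\subsection{The Proof of Proposition \ref{adding}}

An example in discrete time shows what we are aiming for.

\begin{example}[A Doeblin chain]
\label{toy}
Let $(Z_n)_{n \in \Z}$ be a stationary Markov chain whose kernel satisfies $P(x,\cdot) \geq p \nu$ for {\em every} $x$. Write $p\nu(dy) = r(x,y) P(x,dy)$. Let $(U_n)_{n \in \Z}$ be i.i.d.\ uniform variables, independent of the chain, and call $n$ a regeneration if $U_n < r(Z_{n-1},Z_n)$. Whatever the past, a regeneration occurs with probability $p$, and then $Z_n$ has law $\nu$. So the regenerations are independent coin-flips, and they cut $(Z,U)$ into conditionally independent pieces. Thanks to the $U_n$, the law of a piece has no atoms, and a piece of length $k$ can be traded for $k$ uniform variables. Hence $(Z,U)$ is finitarily isomorphic to an i.i.d.\ sequence. \erk
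\end{example}

In general the minorization holds only for $x$ in some set $C$. The chance of a regeneration is then proportional to the chance of being in $C$, which depends on the time since the last regeneration. We will cancel this dependence by changing the threshold for $U_n$. For that, the chance of being in $C$ has to stay bounded below, and the next lemma will ensure that it does.

\subsubsection{Drift at all large times}

\begin{lemma}
\label{drift}
Let $X$ be exponentially ergodic. There are a measurable function $V \geq 1$, constants $\tau, K < \infty$ and $\delta \in (0,1]$, and a probability measure $\nu \ll \pi$, with $\pi V \leq K$ and $\nu V \leq K$, such that the following holds. Let $C = \ns{V \leq 2K}$. For each $t \geq \tau$ and $\pi$-almost every $x$,
\begin{equation}
\label{drift-eq}
P_t V(x) \leq \frac{V(x) + K}{4} \quad \text{and} \quad P_t(x, \cdot) \geq \delta \one_C(x) \nu.
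\end{equation}
\end{lemma}

\begin{proof}
We use the notation of Proposition \ref{standard}. Set $V = \int_0^1 P_s V_0 \, ds$, so that $\pi V = \pi V_0$. Since $\pi = \pi Q^N \geq \delta_0 \pi(C_0) \nu$, we have $\nu \ll \pi$ and $\nu V < \infty$. Let $K = \max(4 \pi V, \nu V)$.

Fix $t \geq 2$. The inequalities below hold $\pi$-almost everywhere, and may be integrated over the time parameter by Fubini's theorem. Write $u \in [t,t+1)$ as $u = k + s$, with $k \geq t-1$ an integer and $s \in [0,1)$. Then
$$P_u V_0 = P_s Q^k V_0 \leq \pi V_0 + R \theta^{t-1} P_s V_0.$$
As $u$ runs through $[t,t+1)$, its fractional part runs once through $[0,1)$. Hence
$$P_t V = \int_t^{t+1} P_u V_0 \, du \leq K/4 + R\theta^{t-1} V.$$

Next let $k = \lfloor t \rfloor - 1$ and $s \in [0,1]$. We have $P_t \one_{C_0} = P_s Q^k h$, where $h = P_{t-s-k} \one_{C_0}$ satisfies $0 \leq h \leq 1$ and $\pi h = \pi(C_0)$. Thus $|P_t \one_{C_0} - \pi(C_0)| \leq R \theta^{t-2} P_s V_0$, and integrating over $s$ gives
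$$|P_t(x, C_0) - \pi(C_0)| \leq R \theta^{t-2} V(x).$$
Choose $\tau \geq N+2$ so that $R\theta^{\tau-1} \leq 1/4$ and $2KR\theta^{\tau-N-2} \leq \pi(C_0)/2$. For $t \geq \tau$ and almost every $x \in C$, we get $P_{t-N}(x,C_0) \geq \pi(C_0)/2$. Since $P_t = P_{t-N}Q^N$, we may take $\delta = \delta_0 \pi(C_0)/2$.
\end{proof}

\subsubsection{Extending Example \ref{toy}}

\begin{proof}[Proof of Proposition \ref{adding}]
We use the notation of Lemma \ref{drift}, and set $p = \delta/2$. Choose a jointly measurable $r_t(x,y) \in [0,1]$ such that for each $t \geq \tau$ and $\pi$-almost every $x$,
\begin{equation}
\label{density}
r_t(x,y) P_t(x,dy) = \delta \one_C(x) \nu(dy).
\end{equation}
In this proof $\Pi$ is the set of points of $W$. Let $G$ be the set of $c \in \Pi$ such that $\Pi$ has no point in $[c-\tau,c)$. It is frequent by Lemma \ref{windows} \eqref{recur}, and we regard it as part of each process below. Write $G = \ns{t_n}_{n \in \Z}$ in increasing order, with $t_0 \leq 0 < t_1$, and let $d_n = t_n - t_{n-1} > \tau$. The indices are only for notation, and every rule below commutes with translations. The marks on $\Pi \setminus G$ are never used or changed, so we do not mention them again.

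Let $Z_n = X_{t_n}$. Since $X$ is independent of $W$, given $\Pi$ the sequence $Z$ is a Markov chain with marginals $\pi$ and kernels $P_{d_n}$.

\medskip
\noindent {\em Step 1: removing the paths between the points of $G$.}
Store the path of $X$ on $[t_{n-1},t_n]$ at the point $t_n$, together with the uniform mark that is already there. Given $(\Pi,Z)$, these pairs are independent. The law of the $n$th pair is a measurable function of $(d_n, Z_{n-1}, Z_n)$, and has no atoms because of the uniform mark. Recode each pair as a single uniform variable $U_n$. We obtain
$$X \times W \approx (\Pi, Z, U),$$
where the $U_n$ are i.i.d.\ uniform and independent of $(\Pi,Z)$, and $(Z_n,U_n)$ is a mark at $t_n$.

\medskip
\noindent {\em Step 2: defining the regenerations.}
Define measures $\mu_{k,n}$ for $n \geq k$ by
\begin{equation}
\label{recursion}
\mu_{k,k} = \nu \quad \text{and} \quad \mu_{k,n} = \frac{\mu_{k,n-1} P_{d_n} - p \nu}{1-p} \quad \text{for } n > k.
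\end{equation}
Note that $\mu_{k,n}$ is a function of $(d_{k+1}, \ldots, d_n)$. We claim that it is a probability measure, with $\mu_{k,n} \ll \pi$ and $\mu_{k,n} V \leq K$. This holds for $n = k$. If it holds for $\mu = \mu_{k,n-1}$, then $\mu(C) \geq 1/2$ by Markov's inequality, and so $\mu P_{d_n} \geq p\nu$ by \eqref{drift-eq}. Thus $\mu_{k,n}$ is a probability measure. Moreover $\mu_{k,n} \leq 2 \mu P_{d_n} \ll \pi$, and \eqref{drift-eq} gives $\mu_{k,n} V \leq 2(K+K)/4 = K$. This proves the claim. It follows that for $n > k$,
$$a_{k,n} := \frac{1}{2 \mu_{k,n-1}(C)} \in [1/2, 1].$$

Call $n$ \dff{sure} if $U_n < \frac12 r_{d_n}(Z_{n-1},Z_n)$. Given $\Pi$, this has probability $p \pi(C) > 0$. Since $X \times W$ is mixing, the sure indices are almost surely unbounded in both directions. We define the \dff{regenerations} by the following rule: if $k$ is the last regeneration before $n$, then $n$ is a regeneration exactly when
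$$U_n < q_n := a_{k,n} \, r_{d_n}(Z_{n-1},Z_n).$$
A sure index passes this test for every $k$. So we may declare the sure indices to be regenerations and run the rule forward from each of them, and the results are consistent. Let $\xi_n$ be the indicator that $n$ is a regeneration.

\medskip
\noindent {\em Step 3: the law of the regenerations.}
In this step we condition on $\Pi$. Let $\mc F_n = \sigma(Z_j, U_j : j \leq n)$, and note that $\xi_n$ is $\mc F_n$-measurable. By \eqref{density}, on the event that $k$ is the last regeneration before $n$,
\begin{align*}
\P(Z_n \in dy,\ \xi_n = 1 \mid \mc F_{n-1}) &= a_{k,n} \delta \one_C(Z_{n-1}) \nu(dy), \\
\P(Z_n \in dy,\ \xi_n = 0 \mid \mc F_{n-1}) &= Q_{k,n}(Z_{n-1},dy),
\end{align*}
where $Q_{k,n}(x,\cdot) = P_{d_n}(x,\cdot) - a_{k,n} \delta \one_C(x) \nu$. The first formula shows that given $\xi_n = 1$, the state $Z_n$ has law $\nu$ and is independent of $\mc F_{n-1}$. Both formulas involve the past only through $Z_{n-1}$ and $k$. Hence, for every $k$,
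\begin{equation}
\label{regen}
\text{given $\xi_k = 1$, the sequence $(Z_n,\xi_n)_{n \geq k}$ is independent of $\mc F_{k-1}$.}
\end{equation}
Moreover, given $\xi_k = 1$, the probability that the next regeneration is $\ell$ and that $(Z_k, \ldots, Z_{\ell-1}) \in dz$ is
\begin{equation}
\label{cycle}
\nu(dz_k) \Big( \prod_{n=k+1}^{\ell-1} Q_{k,n}(z_{n-1},dz_n) \Big) a_{k,\ell} \, \delta \one_C(z_{\ell-1}).
\end{equation}
We chose $a_{k,n}$ so that $a_{k,n} \delta \mu_{k,n-1}(C) = p$. By \eqref{recursion}, we therefore have $\mu_{k,n-1} Q_{k,n} = (1-p) \mu_{k,n}$, and the measure \eqref{cycle} has total mass $p(1-p)^{\ell-k-1}$. Together with \eqref{regen}, this gives $\P(\xi_n = 1 \mid \xi_j,\ j < n) = p$. Thus the $\xi_n$ are i.i.d.\ with mean $p$.

Now apply \eqref{regen} at both $k$ and $\ell$. Given that these are consecutive regenerations, the \dff{cycle} $(Z_k, \ldots, Z_{\ell-1})$ is independent of the family of pairs $(Z_n,\xi_n)$ with $n \notin [k,\ell)$. So given $\xi$, the cycles are independent, and the law of a cycle is the normalization of \eqref{cycle}. This law is a function of $(d_{k+1}, \ldots, d_\ell)$.

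\medskip
\noindent {\em Step 4: recoding.}
Set
$$U'_n = \begin{cases} U_n/q_n & \text{if } \xi_n = 1, \\ (U_n - q_n)/(1-q_n) & \text{if } \xi_n = 0. \end{cases}$$
Given $\Pi$, $Z$, and $(U_j)_{j \neq n}$, the threshold $q_n$ is known, so $U'_n$ is uniform and independent of $\xi_n$. These data and $\xi_n$ together determine all of $\xi$ and all $U'_j$ with $j \neq n$. Hence the $U'_n$ are i.i.d.\ uniform and independent of $(\Pi,Z,\xi)$.

If $\xi_n = 1$ and $U'_n < 1/2$, then $n$ is sure. Thus the times $t_n$ with $n$ sure contain an independent thinning of $G$ with retention probability $p/2$, and they are frequent by Lemma \ref{windows} \eqref{recur}. To compute the marks $(\xi_n,U'_n)$ in $[-1,1]$, we need only look back to the second sure time before $-1$. To recover the marks $U_n$ in $[-1,1]$, we need only look back to the last regeneration before $-1$. Therefore
$$(\Pi,Z,U) \approx (\Pi, \xi, Z, U').$$

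For consecutive regenerations $k < \ell$, store $(Z_n,U'_n)_{k \leq n < \ell}$ at $t_k$. By Step 3, given $(\Pi,\xi)$ these marks are independent, and each has a law without atoms that is a function of $(d_{k+1}, \ldots, d_\ell)$. Recode the mark at $t_k$ as $\ell - k$ independent uniform variables, and place these at $t_k, \ldots, t_{\ell-1}$. Every point of $G$ now carries a coin-flip $\xi_n$ and a uniform variable, and all of these are independent given $\Pi$. Recoding each such pair as one uniform variable, we arrive at a process with the law of $W$.
\end{proof}

\subsection{The Proof of Proposition \ref{extract}}

In this subsection $X$ is nontrivial and exponentially ergodic. By Proposition \ref{adding}, it is a finitary factor of $W$, so Lemma \ref{windows} \eqref{recur} applies to it.

We have no independent clock now, so we must find markers in the path of $X$. They will not be regeneration times. We only ask that they be rare, and that they be defined by a local rule. After conditioning on the markers and on the path near them, the remaining pieces of the path will be independent, and some of them will have randomness to spare.

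\subsubsection{Rare markers}

A point process $\Lambda$ that is a factor of $X$ has \dff{range} $\rho$ if $\Lambda \cap [u,v]$ is a measurable function of $X|_{[u-\rho,v]}$ for all $u \leq v$. By Lemma \ref{windows} \eqref{recur}, such a point process is frequent if its intensity is positive.

\begin{lemma}
\label{markers}
There is a point process $\Lambda_0$ of range $2$ with positive and finite intensity. Furthermore, there is $\rho < \infty$ such that for every $\varepsilon > 0$, there is a point process of range $\rho$ with intensity in $(0,\varepsilon)$.
\end{lemma}

\begin{proof}
Choose a continuous $f: S \to [0,1]$ such that $f(X_0)$ is not almost surely constant. Since $\beta(t) \to 0$, there is $t > 0$ with $\P(f(X_0) \neq f(X_t)) > 0$. For $h \in (0,1)$, consider the continuous process
$$g(u) = \int_{u-h}^{u} f(X_s) \, ds.$$
By right-continuity, if $h$ is small, then $g(h) \neq g(t+h)$ with positive probability. These two variables have the same law, so for some $b$ we have $g(h) < b < g(t+h)$ with positive probability. Considering the first time after $h$ at which $g$ equals $b$, we find $\eta \in (0,1)$ such that
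$$\Lambda_0 = \ns{u \in \R : g(u) = b \text{ and } g < b \text{ on } [u-\eta,u)}$$
is nonempty with positive probability. It has range $2$, and its points are at least $\eta$ apart.

Let $\zeta_k$ be the first point of $\Lambda_0$ in $[k,k+1]$, with $\zeta_k = \infty$ if there is none, and let $\alpha = \P(\zeta_0 < \infty) > 0$. By stationarity, the law of $\zeta_k$ has no finite atoms. Fix $k > 3$ with $\beta(k-3) < \alpha^2$. By \eqref{mix}, for every countable set $A$,
$$\P(\zeta_0 < \infty,\ \zeta_k < \infty,\ \zeta_k - \zeta_0 \notin A) \geq \alpha^2 - \beta(k-3) > 0.$$
It follows that the finite measure on $(0,k+1]$ given by
$$\gamma(\Delta) = \E \, \# \ns{ (s,u) \in \Lambda_0^2 : u \in [0,1),\ u - s \in \Delta}$$
is not carried by a countable set. So for each $\varepsilon > 0$, there is a Borel set $\Delta \subseteq (0,k+1]$ with $0 < \gamma(\Delta) < \varepsilon$. The points $u \in \Lambda_0$ such that $u - s \in \Delta$ for some $s \in \Lambda_0$ form a point process with intensity in $(0,\varepsilon)$ and range $\rho = k+3$.
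\end{proof}

We keep $\rho$, $\zeta_0$, and $\alpha$ from this proof, and set $D = \rho + 1$. Choose $L > 2$, and then a point process $\Lambda$ of range $\rho$ with positive and finite intensity, such that
\begin{equation}
\label{choice}
2\beta(L-2) < \alpha/2 \quad \text{and} \quad \P\big(\Lambda \cap [-L-D,L+D] \neq \emptyset\big) < \alpha/2.
\end{equation}
We call the points of $\Lambda$ \dff{markers}. If $c$ is a marker, then $c'$ denotes the next one. The \dff{collar} and the \dff{filler} of $c$ are
$$B_c = (T_cX)|_{[-D,D]} \quad \text{and} \quad F_c = (T_cX)|_{[0,c'-c]}.$$
Let $Y$ be the process of markers marked by their collars, and let $e_c = (c'-c, B_c, B_{c'})$.

\subsubsection{The law of the fillers}

The collars allow us to use the Markov property at rational times only.

\begin{lemma}
\label{fillers}
There is a probability kernel $\kappa$ such that given $Y$, the fillers are independent and $F_c$ has law $\kappa(e_c)$.
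\end{lemma}

\begin{proof}
Fix rationals $u < v$. Let $H$ be the event that there is a marker $c$ with
\begin{equation}
\label{capture}
c' - c > 2D, \qquad c - D < u < c - \rho, \qquad c' < v < c' + D.
\end{equation}
Such a $c$ is unique, since it is the last marker before $u + D$. As $\Lambda$ has range $\rho$, the event $H$, and the points $c$ and $c'$ on it, are determined by $X|_{[u,v]}$. Let
$$\Theta = \big(c,\ c',\ X|_{[u,c+D]},\ X|_{[c'-D,v]}\big)$$
on $H$, and let $\Theta = (X_u,X_v)$ otherwise. Let $O$ be the restriction of $X$ to the complement of $(u,v)$. By the Markov property, $X|_{[u,v]}$ and $O$ are conditionally independent given $(X_u,X_v)$. Since $\Theta$ is a function of $X|_{[u,v]}$ that determines $(X_u,X_v)$, they are also conditionally independent given $\Theta$.

The event $H$ is determined by $\Theta$, and also by $Y$. On $H$, knowing $(O,\Theta)$ is the same as knowing $c$, $c'$, and the path of $X$ outside $(c+D,c'-D)$. Since $\rho < D$, these data determine all the markers; so this is the same as knowing $Y$ and all the fillers other than $F_c$. Also, on $H$, the variable $\Theta$ is a function of $(c,e_c)$. We conclude that on $H$, the conditional law of $F_c$ given $Y$ and the other fillers is a measurable function of $(c,e_c)$.

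Every marker with $c' - c > 2D$ satisfies \eqref{capture} for some rational pair $(u,v)$, and the first such pair in a fixed enumeration is a function of $(c,c')$. If $c' - c \leq 2D$, then $F_c$ is itself a function of $e_c$. Thus there is a single kernel $\tilde\kappa$ such that, for every marker $c$, the law of $F_c$ given $Y$ and the other fillers is $\tilde\kappa(c,e_c)$. As this depends only on $Y$, the fillers are independent given $Y$.

It remains to remove the dependence on $c$. The mean measure of the random set $\ns{(c,e_c,F_c) : c \in \Lambda}$ is invariant under translations of the first coordinate. It is therefore the product of Lebesgue measure and a finite measure $M$ on pairs $(e,F)$. Let $\kappa(e)$ be the conditional law of $F$ given $e$ under $M$. Both $\kappa(e)$ and $\tilde\kappa(c,e)$ disintegrate the mean measure over $(c,e)$, so they agree almost everywhere for that measure. That is, almost surely $\tilde\kappa(c,e_c) = \kappa(e_c)$ for all $c \in \Lambda$.
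\end{proof}

Call a marker $c$ \dff{special} if $F_c$ is not an atom of $\kappa(e_c)$.

\begin{lemma}
\label{special}
The special markers are frequent.
\end{lemma}

\begin{proof}
Suppose that almost surely no marker is special. Let $O$ be the restriction of $X$ to the complement of $(-L,L)$. The last marker before $-L-D$, the first marker after $L+D$, and their collars are functions of $O$. Let $H$ be the event that these two markers are consecutive. On $H$, the filler between them is one of the atoms of a measure that is a function of $O$, and this filler determines $\zeta_0$. Hence there is a countable set $A(O) \subset [0,1]$, enumerated by measurable functions of $O$, such that $\zeta_0 \in A(O)$ almost surely on $H \cap \ns{\zeta_0 < \infty}$. By \eqref{choice},
$$\P(\zeta_0 \in A(O)) > \alpha/2.$$
On the other hand, $\zeta_0$ is a function of $X|_{[-2,1]}$. By two applications of \eqref{mix}, the law of $(\zeta_0,O)$ is within $2\beta(L-2) < \alpha/2$ of a product measure whose first factor is the law of $\zeta_0$. Since $\zeta_0$ has no finite atoms, the event $\ns{\zeta_0 \in A(O)}$ is null for that product measure, a contradiction.

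So for large $m$, with positive probability there is a special marker $c$ with $[c,c'] \subseteq [-m,m]$. This event depends only on $X|_{[-m-D,m+D]}$, and Lemma \ref{windows} \eqref{recur} completes the proof.
\end{proof}

\subsubsection{Resampling the special fillers}

\begin{proof}[Proof of Proposition \ref{extract}]
Let $Y^*$ consist of $Y$, the set of special markers, and the fillers of the markers that are not special. Since $\Lambda$ is frequent, passing from $X$ to $Y^*$ together with the special fillers has exponential tails in both directions. By Lemma \ref{fillers}, given $Y^*$ the special fillers are independent, and the law of $F_c$ is the normalized non-atomic part of $\kappa(e_c)$. By Lemma \ref{special}, we may recode them to obtain
$$X \approx (Y^*,U),$$
where, given $Y^*$, the marks $U$ on the special markers are i.i.d.\ uniform.

If $s < s'$ are consecutive special markers, recode $U_s$ as an independent pair, consisting of a uniform variable $U'_s$ and a copy of $W|_{[0,s'-s)}$. Translate this copy to $[s,s')$. Given $(Y^*,U')$, the translated copies are independent marked Poisson point processes on intervals that partition $\R$. So their union has the law of $W$ and is independent of $(Y^*,U')$. The copies can be recovered by cutting the union at the special markers, which are frequent. Since $(Y^*,U')$ has the same law as $(Y^*,U)$, we conclude that
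\begin{equation*}
X \approx (Y^*,U) \approx (Y^*,U') \times W \approx X \times W. \qedhere
\end{equation*}
\end{proof}

\subsection{The Proof of Proposition \ref{necessity}}

\begin{proof}[Proof of Proposition \ref{necessity}]
Let $X = \phi(\Pi)$, where $\phi$ has the almost surely finite coding window $w$. Outside an event of probability $\P(w > n)$, the state $X_0$ equals a function of $\Pi|_{[-n,n]}$. The same is true of $X_t$ and $\Pi|_{[t-n,t+n]}$. If $t > 2n$, these two functions are independent, and so
\begin{equation}
\label{lower}
\beta(t) \leq 4 \P(w > n) \quad \text{for } t > 2n.
\end{equation}
Thus $\beta(t) \to 0$, and Proposition \ref{standard} \eqref{small} applies. Choose a measurable $r(x,y) \in [0,1]$ with $r(x,y) Q^N(x,dy) = \delta_0 \one_{C_0}(x) \nu(dy)$.

Let $(\Pi',X')$ be an independent copy of $(\Pi,X)$, and let $(U_j)_{j \geq 1}$ be i.i.d.\ uniform variables, independent of both. Set $Z_j = X_{jN}$ and $Z'_j = X'_{jN}$. Let $\sigma$ be the first $j \geq 1$ for which the event
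$$E_j = \ns{U_j < r(Z_{j-1},Z_j) \, r(Z'_{j-1},Z'_j)}$$
occurs. Given $Z_0$ and $\sigma = j$, the pair $(Z_j,Z'_j)$ has law $\nu \otimes \nu$, and afterwards each chain moves according to $Q^N$. Hence $(Z_0,Z_n)$ and $(Z_0,Z'_n)$ have the same law on the event $\ns{\sigma \leq n}$. The second pair has law $\pi \otimes \pi$, so $\beta(nN) \leq \P(\sigma > n)$.

Now $\P(E_1) = \delta_0^2 \pi(C_0)^2 > 0$. Since $\phi$ is finitary, $E_1$ contains, up to a null set, an event of positive probability that depends only on $U_1$ and on the restrictions of $\Pi$ and $\Pi'$ to a bounded interval. For a large fixed $m$, the corresponding subevents of $E_m, E_{2m}, \ldots$ are independent. So $\P(\sigma > n)$ decays exponentially, and since $\beta$ is nonincreasing, so does $\beta$.
\end{proof}

\section{The Proof of Theorem \ref{counter}}

\subsection{A point process with echoes}

We define $\Gamma$ as a factor of $W$. Let $c < c'$ be consecutive points of $W$, and call $[c,c')$ a \dff{cell}. Use the mark of $c$ to generate a Poisson point process of intensity one on $[0,1)$, whose points we call \dff{phases}, and an infinite sequence of independent fair coin-flips for each phase. For each phase $u$ and each integer $k \geq 0$, put a point of $\Gamma$ at $c + u + k$ if this location is in the cell and the $k$th coin-flip for $u$ is heads. The cells themselves are not recorded in $\Gamma$.

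The key property of $\Gamma$ is that whatever it can do on an interval, it can do twice in a row. Let $m \geq 1$ be an integer, and let $J = [-m,m)$.

\begin{lemma}
\label{echo}
If $\mc D$ is a measurable set with $\P(\Gamma|_J \in \mc D) > 0$, then
$$\P\big( \Gamma|_J \in \mc D \text{ and } (T_{2m}\Gamma)|_J = \Gamma|_J \big) > 0.$$
\end{lemma}

\begin{proof}
Group the points of $\Gamma|_J$ by their fractional parts. Each group has the form $u + A$, where $u \in [0,1)$ and $A$ is a nonempty subset of $\ns{-m, \ldots, m-1}$. Let $\chi$ be the product of Lebesgue measure and counting measure on the pairs $(u,A)$. Almost surely, distinct phases give distinct fractional parts, whether or not they belong to the same cell. So given the points of $W$, the groups form a Poisson point process whose intensity measure is finite and absolutely continuous with respect to $\chi$.

Let $H$ be the event that $W$ has no point in $[-m,3m)$. On $H$, this intensity measure is $2^{-2m}\chi$. It follows that the law of $\Gamma|_J$ is absolutely continuous with respect to its conditional law given $H$, and so $\P(\Gamma|_J \in \mc D,\ H) > 0$.

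On $H$, one cell contains both $J$ and $J + 2m$. Condition on this cell, on its phases, and on the coin-flips used in $J$. If there are $j$ phases, then with probability $2^{-2mj} > 0$ the coin-flips used in $J + 2m$ repeat those used in $J$.
\end{proof}

\subsection{Echoes are an obstruction}

\begin{proof}[Proof of Theorem \ref{counter}]
The restriction of $\Gamma$ to $[s,t]$ is determined by $W|_{[c,t]}$, where $c$ is the last point of $W$ in $(-\infty,s]$. So $\Gamma$ is a factor of $W$ with exponential tails. By \eqref{poisson}, both $\Gamma$ and $\Gamma \times \Pi$ are factors of $\Pi$ with exponential tails. Resampling $W$ on $(-\infty,0]$ gives a copy of $\Gamma$ that is independent of $\Gamma|_{(-\infty,0]}$, and that agrees with $\Gamma$ on $[t,\infty)$ unless $W$ has no point in $(0,t]$. This proves \eqref{c-mix}.

For \eqref{c-sinai}, suppose that $\psi$ is finitary and $\psi(\Gamma)$ is a Poisson point process. For large $m$, there is an event $\ns{\Gamma|_J \in \mc D}$ of positive probability on which $\psi(\Gamma)|_{[-1,1]}$ is nonempty and is a function of $\Gamma|_J$. By Lemma \ref{echo} and equivariance, with positive probability $\psi(\Gamma)$ has two points at distance exactly $2m$. This is impossible for a Poisson point process.

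For \eqref{c-weak}, note that $\Pi$ is a projection of $\Gamma \times \Pi$. Suppose that a finitary isomorphism, with finitary inverse, takes the independent pair $(\Gamma,\Pi)$ to a Poisson point process $\Pi'$. Let $\zeta$ be the first point of $\Gamma$ in $[-1,1]$, with $\zeta = \infty$ if there is none. Since the inverse is finitary, there are $n \geq 1$ and an event $E \subseteq \ns{\zeta < \infty}$ of positive probability such that $E$, and the value of $\zeta$ on $E$, are determined by $\Pi'|_{[-n,n]}$. Since the isomorphism is finitary, there are $m > n$ and an event $\ns{(\Gamma,\Pi)|_J \in \mc D}$ of positive probability that is contained in $E$ up to a null set.

Let $f(\gamma) = \P((\gamma,\Pi|_J) \in \mc D)$. Consider the event that $(\Gamma,\Pi)|_J$ and $(T_{2m}(\Gamma,\Pi))|_J$ both lie in $\mc D$ and have the same first coordinate. Its probability is
$$\E\big[ f(\Gamma|_J)^2 \, ; \ (T_{2m}\Gamma)|_J = \Gamma|_J \big],$$
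which is positive by Lemma \ref{echo}, applied to the set $\ns{f > 0}$. On this event, both $E$ and its translate by $2m$ occur, and $\zeta = \zeta \circ T_{2m}$. But the two events, and the two values on them, are determined by $\Pi'$ on the disjoint intervals $[-n,n]$ and $[2m-n,2m+n]$. They are therefore independent. Since $\zeta$ has no finite atoms, the equality has probability zero, a contradiction.
\end{proof}

\section{Concluding remarks}

The exponential tails in Theorem \ref{new} cannot be replaced by any faster type of decay, even with finitely many states. The generator of a nontrivial irreducible finite chain has an eigenfunction $h$ with an eigenvalue $z \neq 0$. Then $\pi h = 0$ and $\E[\overline{h(X_0)} h(X_t)] = e^{zt} \pi(|h|^2)$, so $\beta(t)$ is bounded below by a multiple of $|e^{zt}|$. By \eqref{lower}, for every factor from a Poisson point process to this chain, $\P(w > n)$ is bounded below by an exponential.

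The equivalence of \eqref{fac} and \eqref{iso} passes to every process that is finitarily isomorphic to a nontrivial Markov process. For example, a regenerative process as in Theorem \ref{old} is finitarily isomorphic to the Markov process that records the current piece and the time since that piece began. Under the hypotheses of Theorem \ref{old}, this Markov process is exponentially ergodic by classical renewal theory \cite[Section VII.2]{Asm}. Thus Theorem \ref{new} contains Theorem \ref{old}.

Theorem \ref{counter} shows that, outside this class, exponential mixing in total variation is not enough. The process $\Gamma$ has exact repetitions at arbitrarily large distances, which a stronger independence assumption would rule out. In discrete time, Smorodinsky \cite{Smo} proved that finitely dependent processes on a finite alphabet are finitarily isomorphic to Bernoulli shifts. Our proof of Lemma \ref{fillers} depends on the Markov property, and we do not know the answer to the following.

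\begin{question}
Let $X$ be a process with c\`adl\`ag paths that is not constant. Suppose that $X|_{(-\infty,0]}$ and $X|_{[1,\infty)}$ are independent. Must $X$ be finitarily isomorphic to a Poisson point process?
\end{question}

\end{document}
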